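# The average cost of p-pass Shellsort is $p\,n^{1+(2+o(1))/p}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jiang, Li and Vitányi proved that Shellsort with $p$ passes needs $\Omega(pn^{1+1/p})$ comparisons on average. We improve this to $\Omega(pn^{1+2/(p+\log_2p+5)})$ for every gap sequence, uniformly for $p\le\log_2 n$. We also construct gap sequences showing that the constant 2 is optimal; the best previous upper bound had 3 in its place. A simpler argument improves the Jiang–Li–Vitányi exponent for every $p\ge2$, and we show that the optimal three-pass cost is $\Theta(n^{3/2})$.

## 1. Introduction

A Shellsort pass with gap $h$ applies insertion sort to each *$h$-chain*, that is, each residue class of positions modulo $h$. Let $A_p(n)$ be the least expected number of comparisons on a uniformly random permutation of $n$ keys, over all decreasing sequences of at most $p$ gaps ending in 1.

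Throughout, $\log=\log_2$ and $1\le p\le\log n$. The positive constants $c,C$, and all implied constants, are absolute.

### Previous results

Jiang, Li and Vitányi [6] proved $A_p(n)=\Omega(pn^{1+1/p})$. Vitányi [10] gave the sequence-dependent bound $\Omega(n\sum_j h_{j-1}/h_j)$, with $h_0=n$. Minimising it over the gaps returns the bound of [6], which to our knowledge is still the best general lower bound.

For two passes, $A_2(n)=\Theta(n^{5/3})$ (Knuth [7]). For three passes, Janson and Knuth [5] proved $A_3(n)=O(n^{23/15})$ and stated conjectures that would give $O(n^{3/2})$. The general lower bound gives only $\Omega(n^{4/3})$.

In 2026, Du and Wan [1] and Yu [11] showed that $O(\log n)$ passes can achieve average cost $O(n\log n)$; Pang [9] reports another independent proof. For a prescribed number of passes, Pang [9] proved
$$A_p(n)\le Cpn\,\bigl(n^3\lceil\log 2n\rceil\bigr)^{1/(p+3/2)}.$$
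Thus the coefficient of $1/p$ in the optimal exponent was known to lie between 1 and 3.

### New results

We show that this coefficient is 2.

**Theorem 1.** $\displaystyle A_p(n)\ge c\,p\,n^{1+2/(p+\log p+5)}$.

**Theorem 2.** $\displaystyle A_p(n)\le C\,p\,n^{1+2/(p+1/2)}\Bigl(\frac{\log n}{p}\Bigr)^4$.

**Corollary.** If $p\to\infty$ and $p=o(\log n)$, then $A_p(n)=p\,n^{1+(2+o(1))/p}$.

For $p=\lfloor\gamma\ln n\rfloor$ with fixed $0<\gamma\le1$ and large $n$, the theorems place $A_p(n)/(n\ln n)$ between $c\gamma e^{2/\gamma}$ and $C\gamma^{-3}e^{2/\gamma}$. The previous bounds were $c\gamma e^{1/\gamma}$ and $C\gamma e^{3/\gamma}$ [9].

For small $p$ the next bound is stronger than Theorem 1. It improves the exponent of [6] for every $p\ge2$.

**Theorem 3.** $A_p(n)\ge c\,p\,n^{1+3/(2p+1)}$. Moreover, $A_3(n)=\Theta(n^{3/2})$.

The lower bounds do not require decreasing gaps. They also hold for $np$ plus the expected number of moves. We do not determine the exact exponent for any fixed $p\ge4$.

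### The idea of Theorem 1

If a key moves about $T$ places along its chain in each pass, its trajectory carries at most about $p\log T$ bits. The trajectory determines the key's rank, so $p\log T\gtrsim\log n$. This is essentially the argument of [6].

We show that roughly another $\log n$ bits are spent on noise. Fix the relative order of the other keys, and consider the interval of ranks that would produce the same trajectory so far. It shrinks from length $n$ to length 1. We prove that, in an amortised sense, each bit by which it shrinks costs one bit of uncertainty about where the key lands, even when its rank is known.

## 2. Preliminaries for the lower bounds

In Sections 2–4 we fix a gap sequence and assume that $n$ is large; bounded $n$ is absorbed by the constants. Pad the sequence to length exactly $p$ by repeating the gap 1. This adds no moves.

Let $M$ be the expected number of moves, where a move exchanges two keys adjacent in a chain, and put
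$$T=1+\lfloor 2M/(np)\rfloor .$$
The original sequence makes at least $\max(M,\log n!)\ge\max(M,np/2)\ge npT/4$ comparisons on average. It therefore suffices to bound $T$ from below.

Positions and ranks lie in $[n]=\{1,\dots,n\}$. "Key $r$" is the key of rank $r$, and $x_r$ is its input position. We use the *zero-one principle*: the set of positions holding keys $1,\dots,r$ after a given pass depends only on the set $\{x_1,\dots,x_r\}$. In particular, the position of key $r$ depends only on $x_r$ and $\{x_1,\dots,x_{r-1}\}$.

Choose $X\in[n]$ uniformly and independently of the input, and *tag* the key that starts at $X$. Let $R$ be its rank and $\pi_j$ its position after pass $j$. Then $\pi_0=X$ and $\pi_p=R$ are independent and uniform. Put $d_j=(\pi_j-\pi_{j-1})/h_j$. Each move displaces two keys by one place, so
$$\sum_{j=1}^p\mathbb E|d_j|\le 2M/n\le pT. \tag{1}$$
Define the doubly stochastic matrix
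$$f_j(i,r)=\Pr(\text{key $r$ is at position $i$ after pass $j$})=\Pr(\pi_j=i\mid R=r).$$

Our basic tool is a permutation analogue of the Margulis–Russo formula. We state it in a form that allows conditioning.

**Lemma 4.** Let $I$ be an interval of $m$ ranks, and translate all ranks so that $I=\{1,\dots,m\}$. Consider an input distribution under which:

- the set of input positions of the keys below $I$ is fixed;
- the keys of $I$ are placed uniformly at random in a fixed set $V$ of $m$ positions.

Let $Y$ be the rank found at a given position after a given pass. For $S\subseteq V$ and $r\in I$ put
$$f(r)=\Pr(Y=r),\qquad q_S(r)=\Pr(Y=r,\ x_r\in S),\qquad g_S(r)=q_S(r)-\frac{|S|}{m}f(r).$$
Then
$$|g_S(r)|\le\frac{\sqrt{|S|}}{\min(r,m+1-r)}, \tag{2}$$
and for $1\le r<m$ and $\lambda>0$,
$$|g_S(r+1)-g_S(r)|\le\frac{\lambda\sqrt{|S|}\,\bigl(f(r)+f(r+1)\bigr)+2me^{-2\lambda^2}}{\min(r,m-r)}. \tag{3}$$

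*Proof.* For $0\le r\le m$ let $V_r=\{x_1,\dots,x_r\}$ and $N_r=|V_r\cap S|-r|S|/m$. By the zero-one principle, $V_r$ determines the event $\{Y\le r\}$.

Given $V_r$, the position $x_r$ is uniform in $V_r$. Given $V_{r-1}$, it is uniform in $V\setminus V_{r-1}$. Writing $\mathbf 1_{Y=r}=\mathbf 1_{Y\le r}-\mathbf 1_{Y\le r-1}$, we obtain
$$g_S(r)=\frac{\mathbb E[\mathbf 1_{Y\le r}N_r]}{r}+\frac{\mathbb E[\mathbf 1_{Y\le r-1}N_{r-1}]}{m-r+1}. \tag{4}$$
For $1\le r<m$, the same two facts give
$$\mathbb E\Bigl[\frac{N_r}{r}\Bigm|V_{r+1}\Bigr]=\frac{N_{r+1}}{r+1},\qquad 
\mathbb E\Bigl[\frac{N_r}{m-r}\Bigm|V_{r-1}\Bigr]=\frac{N_{r-1}}{m-r+1}.$$
Subtracting two consecutive instances of (4) therefore yields
$$g_S(r+1)-g_S(r)=\frac{\mathbb E[\mathbf 1_{Y=r+1}N_r]}{r}+\frac{\mathbb E[\mathbf 1_{Y=r}N_r]}{m-r}. \tag{5}$$

The variable $N_r$ is a centred hypergeometric variable with sample size $|S|$. Hence $\mathbb E|N_r|\le\frac12\sqrt{|S|}$, and $\Pr(|N_r|>\lambda\sqrt{|S|})\le2e^{-2\lambda^2}$ by Hoeffding's inequality for sampling without replacement [4]. Also $|N_r|\le m$. Now (2) follows from (4), and (3) from (5). ∎

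## 3. The lower bounds in Theorem 3

Since $\sum_{d\in\mathbb Z}e^{-|d|/T}\le3T$, at most $e^{10p}(3T)^k$ vectors in $\mathbb Z^k$ have $\ell^1$-norm at most $10pT$.

Fix $0\le k\le p$. By this count, for each position $i$ there are deterministic sets $S_i,D_i\subseteq[n]$ with
$$|S_i|\le K:=e^{10p}(3T)^k,\qquad |D_i|\le K':=e^{10p}(3T)^{p-k},$$
such that $\pi_k=i$ and $\sum_j|d_j|\le10pT$ together imply $X\in S_i$ and $R\in D_i$.

By (1) and Markov's inequality, with probability at least $1-\frac1{10}-\frac25=\frac12$ we have both $\sum_j|d_j|\le10pT$ and $\min(R,n+1-R)\ge n/5$. For ranks $r$ in this range, (2) with $I=[n]$ gives
$$\Pr(\pi_k=i,\ R=r,\ X\in S_i)\le\frac1n\Bigl(\frac Kn f_k(i,r)+\frac{5\sqrt K}{n}\Bigr).$$
Summing over $i$ and over such $r\in D_i$, we get
$$\frac12\le\frac Kn+\frac{5K'\sqrt K}{n}.$$

Thus $n\le C^pT^{\max(k,\,p-k/2)}$. The maximum is at least $2p/3$, so
$$T\ge c\,n^{1/\max(k,\,p-k/2)}.$$
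For $k=\lfloor(2p+1)/3\rfloor$ the maximum is at most $(2p+1)/3$. For $p=3$ and $k=2$ it equals 2. This proves both lower bounds in Theorem 3. ∎

## 4. Proof of Theorem 1

Put $L=(\log n)^4$. We say that an event holds *typically* if it fails with probability $O(1/\log n)$. The letters $m$ and $w$ denote powers of two, with $m\le n$. We write $H$ for Shannon entropy.

### 4.1 The entropy budget

Cut each $h_j$-chain into consecutive *cells* of $T$ positions, the last cell possibly shorter. Let $b_j(i)$ be the cell containing $i$, and let $B_j=b_j(\pi_j)$. For a cell $b$ write $f_j(b,r)=\sum_{i\in b}f_j(i,r)$.

Put $\beta_j(i',b)=\frac13 2^{-d}$ if $b$ lies in the chain of $i'$ at a distance of $d$ cells from $b_j(i')$. Put $\beta_j(i',b)=0$ if $b$ lies in another chain. Then
$$\sum_b\beta_j(i',b)\le1,\qquad\sum_{i'}\beta_j(i',b)\le T.$$
With the convention $0/0=0$, define
$$\Gamma_j^r(i',i)=\beta_j(i',b_j(i))\,\frac{f_j(i,r)}{f_j(b_j(i),r)},\qquad s_j=-\log\Gamma_j^R(\pi_{j-1},\pi_j).$$
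The matrix $\Gamma_j^r$ has row sums at most 1, and $0\le s_j<\infty$ almost surely. The variable $s_j$ measures the noise in pass $j$.

**Lemma 5.** $\displaystyle\log n+\sum_j\mathbb E s_j\le p\log T+8p$.

*Proof.* Let $e_j=-\mathbb E\log\beta_j(\pi_{j-1},B_j)$. Then $e_j\le\log3+1+\mathbb E|d_j|/T$, so $\sum_j e_j\le4p$ by (1). By definition,
$$\mathbb Es_j=e_j+H(\pi_j\mid R)-H(B_j\mid R).$$
Gibbs' inequality, applied to the subprobability vectors $\beta_j(\cdot,b)/T$, gives $H(\pi_{j-1}\mid B_j)\le\log T+e_j$. Hence
$$H(\pi_{j-1}\mid R)\le H(B_j\mid R)+\log T+e_j.$$
Combining the two displays,
$$\mathbb Es_j\le\log T+2e_j+H(\pi_j\mid R)-H(\pi_{j-1}\mid R).$$
Sum over $j$, using $H(\pi_0\mid R)=\log n$ and $H(\pi_p\mid R)=0$. ∎

It remains to show that $\sum_j\mathbb Es_j$ is at least about $\log n$.

### 4.2 The interval of indistinguishable ranks

Let $\omega$ be the relative order of the untagged keys. Given $(X,\omega)$, the rank $R$ is uniform on $[n]$. Let $J_j$ be the set of $r$ such that replacing $R$ by $r$, with $(X,\omega)$ fixed, leaves $\pi_0,\dots,\pi_j$ unchanged. Thus
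$$[n]=J_0\supseteq J_1\supseteq\dots\supseteq J_p=\{R\}.$$

We claim that $J_j$ is an interval, and that all $r\in J_j$ give the same arrangement after pass $j$ when keys are named by their input positions. Suppose this holds for $j-1$. For all $r\in J_{j-1}$, the tagged key enters pass $j$ in the same chain with the same companions. Its place in the sorted chain is a nondecreasing function of $r$, and this place determines the new arrangement. The claim follows by induction.

Put $\varepsilon_j=\log|J_j|$ and $\Delta_j=\varepsilon_{j-1}-\varepsilon_j$. Given $(X,\omega,J_{j-1})$, the rank $R$ is uniform on $J_{j-1}$, so:

> **(∗)** Given $(X,\omega,J_{j-1})$, the position $\pi_{j-1}$ is fixed, and the realised value of $\pi_j$ has conditional probability $2^{-\Delta_j}$.

An *$m$-block* is a set $\{am+1,\dots,(a+1)m\}\subseteq[n]$ with $a$ an integer. Let $I_j$ be the largest block with $R\in I_j\subseteq J_j$. These blocks are nested. For fixed $(X,\omega)$ the possible values of $I_j$ partition $[n]$, so $R$ is uniform on $I_j$ given $(X,\omega,I_j)$.

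### 4.3 Smoothness in the rank

Let $\mathcal F_m$ be the $\sigma$-field that records $\lceil\text{rank}/m\rceil$ at every input position. Then $\mathcal F_{2m}\subseteq\mathcal F_m$. Conditionally on $\mathcal F_m$, Lemma 4 applies to every $m$-block.

Let $V_m(r)$ be the set of input positions of the keys $r'$ with $\lceil r'/m\rceil=\lceil r/m\rceil$. Define
$$f_{j,m}(i,r)=\Pr(\text{key $r$ is at $i$ after pass $j$}\mid\mathcal F_m).$$
For $x\in V_m(r)$, let $f_{j,m}(i,r\mid x)$ be the same probability conditioned also on $x_r=x$.

Call $r$ *$m$-central* if it is the $k$-th element of an $m$-block and $\min(k,m+1-k)\ge2m/L$. For such $r$ put
$$S_m(j,i,r,w)=\Bigl\{x\in V_m(r):\ f_{j,m}(i,r\mid x)\ge\max\bigl(2f_{j,m}(i,r),\ L^4w/m\bigr)\Bigr\}.$$
For other $r$ let this set be empty. The set is $\mathcal F_m$-measurable and shrinks as $w$ grows.

Let $W_j$ be the largest $w\in\{1,2,4,\dots\}$ with $X\in\bigcup_mS_m(j,\pi_j,R,w)$, or 0 if there is none. Note that $W_j\le n$. Define
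$$f_j^w(i,r)=\Pr(\pi_j=i,\ W_j\ge w\mid R=r),\qquad U_j=\frac{f_j^{W_j}(\pi_j,R)}{f_j(\pi_j,R)},$$
with $f_j^0=f_j$. The variable $U_j$ is the conditional upper tail function of $W_j$, evaluated at $W_j$. Hence $\Pr(U_j\le u)\le u$ for $0\le u\le1$, and
$$\mathbb E\log(1/U_j)\le\log e. \tag{6}$$

**Lemma 6.** Typically, for all $j$ and all $r'\in[n]$ with $|r'-R|\le W_j$,
$$f_j(\pi_j,r')\ge\tfrac14U_j\,f_j(\pi_j,R).$$

*Proof.* The case $W_j=0$ is trivial. Fix $j,i,r,w$ and $r'\in[n]$ with $|r'-r|\le w$. Abbreviate $S_m=S_m(j,i,r,w)$ and put
$$S'_m=S_m\setminus\bigcup_{m'>m}S_{m'}.$$
The sets $S'_m$ are disjoint, and $S'_m$ is $\mathcal F_m$-measurable.

Condition on $\mathcal F_m$ and suppose $S_m\ne\emptyset$. Then $r$ is $m$-central and $w\le m/L^4$. Apply Lemma 4 to the $m$-block of $r$, position $i$ and pass $j$, keeping the original names of the ranks. For each $S\subseteq S_m$, the definition of $S_m$ gives
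$$q_S(r)=\frac1m\sum_{x\in S}f_{j,m}(i,r\mid x),\qquad g_S(r)\ge\frac12q_S(r)\ge\frac{|S|L^4w}{2m^2}.$$
On the other hand, (2) gives $g_S(r)\le L\sqrt{|S|}/(2m)$. Therefore
$$\sqrt{|S|}\le \frac{m}{L^3w}.$$

The steps from $r$ to $r'$ stay inside the block, and for each of them the denominator in (3) is at least $2m/L-w\ge m/L$. Summing (3) with $\lambda=L$ over these steps gives
$$q_S(r')\ge g_S(r')\ge\frac12q_S(r)-\frac2{Lw}\sum_{|t-r|\le w}f_{j,m}(i,t)-n^{-2}.$$

Take $S=S'_m$ and average over $\mathcal F_m$; an empty set contributes zero to both $q$-terms. Then sum over $m$. The events $\{x_{r'}\in S'_m\}$ are disjoint, and so are the events $\{x_r\in S'_m\}$. We obtain
$$f_j(i,r')\ge\tfrac12f_j^w(i,r)-E(i,r), \tag{7}$$
where
$$E(i,r)=(1+\log n)\Bigl(\frac2{Lw}\sum_{|t-r|\le w}f_j(i,t)+n^{-2}\Bigr)$$
does not depend on $r'$. Since $f_j$ is doubly stochastic, $\frac1n\sum_{i,r}E(i,r)=O(\log n/L)$. Consequently
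$$\Pr\bigl(W_j\ge w,\ f_j^w(\pi_j,R)<4E(\pi_j,R)\bigr)\le\frac4n\sum_{i,r}E(i,r)=O(\log n/L).$$

Take a union bound over the $O(\log^2n)$ pairs $(j,w)$ with $w\le n$. Outside the exceptional event, (7) with $w=W_j$ gives the lemma. ∎

### 4.4 Smooth and non-smooth passes

Call pass $j$ *smooth* if $W_j\ge|J_{j-1}|$. This property depends on the input and on the tagged key. The next lemma shows that a smooth pass pays for its progress $\Delta_j$ in noise.

**Lemma 7.** There are random variables $\xi_j\ge0$ with $\mathbb E\xi_j=O(1)$ such that, typically, every smooth pass $j$ satisfies $s_j+\xi_j\ge\Delta_j$.

*Proof.* Given the input and $X$, choose $R'$ uniformly from $J_{j-1}$. Put
$$\Phi=2^{\Delta_j}\Gamma_j^{R'}(\pi_{j-1},\pi_j),\qquad\Psi=\frac{f_j(B_j,R')}{f_j(B_j,R)}.$$
If pass $j$ is smooth, then $|R'-R|\le W_j$. On the event of Lemma 6 we therefore have
$$2^{\Delta_j-s_j}=2^{\Delta_j}\Gamma_j^R(\pi_{j-1},\pi_j)\le\frac4{U_j}\,\Phi\,\Psi.$$
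So we may take
$$\xi_j=\log(4/U_j)+\log(1+\Phi)+2\log(1+\sqrt\Psi).$$
By (6) and Jensen's inequality, it suffices to bound $\mathbb E\Phi$ and $\mathbb E\sqrt\Psi$.

Given $(X,\omega,J_{j-1})$, the ranks $R$ and $R'$ are independent. By (∗), the expectation of $\Phi$ given $(X,\omega,J_{j-1},R')$ is at most $\sum_i\Gamma_j^{R'}(\pi_{j-1},i)\le1$.

For a cell $b$ let $\varphi_b(r)=\sqrt{f_j(b,r)}$. Let $\varphi_b^*(r)$ be the largest average of $\varphi_b$ over an interval containing $r$. The Hardy–Littlewood maximal inequality [3] states that $\|\varphi_b^*\|_2\le C\|\varphi_b\|_2$. Since $R'$ is uniform on an interval containing $R$,
$$\mathbb E\sqrt\Psi\le\mathbb E\frac{\varphi^*_{B_j}(R)}{\varphi_{B_j}(R)}=\frac1n\sum_{b,r}\varphi_b(r)\varphi_b^*(r)\le\frac Cn\sum_b\|\varphi_b\|_2^2=C.\qquad∎$$

A pass can fail to be smooth only if much noise has already accumulated.

**Lemma 8.** Typically, both of the following hold.

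1. $\Delta_j\le\log T+2\log L$ for every $j$.
2. If pass $j$ is not smooth, then for every $0\le a<j$,
$$s_{a+1}+\dots+s_j\ge\min(\varepsilon_j,\ \varepsilon_a-\varepsilon_{j-1})-7\log L.$$

*Proof.* By (1), the probability that some $|d_j|$ exceeds $TL$ is at most $p/L$. Given $\pi_{j-1}$, at most $3TL$ values of $\pi_j$ have $|d_j|\le TL$. By (∗), $\Pr(|d_j|\le TL,\ 2^{\Delta_j}>TL^2)\le3/L$. This proves part 1.

For part 2 we use four statements. Each fails with probability $O(1/L)$ for a fixed choice of its indices. There are $O(\log^3n)$ choices, so typically all of them hold.

**(i)** *$|I_j|\ge|J_j|/L$, for $0\le j\le p$.*

Condition on $(X,\omega,J_j)$. The statement is trivial if $|J_j|\le L$. Otherwise take the power of two $m\in[|J_j|/L,\,2|J_j|/L)$. Failure puts $R$ among the first or last $m$ elements of $J_j$, which has probability at most $4/L$.

**(ii)** *If $R$ lies in an $m$-block, it is $m$-central.*

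This fails with probability at most $4/L$.

**(iii)** *If $m\ge|I_j|$, then $f_{j,m}(\pi_j,R)\le L/|I_j|$.*

Condition on $(X,\omega,I_j)$ with $|I_j|\le m$. As $R$ ranges uniformly over $I_j$, neither $\pi_j$ nor the data recorded by $\mathcal F_m$ change. Since $\sum_rf_{j,m}(\pi_j,r)=1$, at most $|I_j|/L$ values of $R$ violate the bound.

**(iv)** *If $a<j$ and $|I_a|=m$, then $f_{j,m}(\pi_j,R\mid X)\ge2^{-(s_{a+1}+\dots+s_j)}/L$.*

Let $\pi_a^*$ be the position the tagged key would have after pass $a$ if $R$ were replaced by the least $r$ with $\lceil r/m\rceil=\lceil R/m\rceil$. By the zero-one principle, $\pi_a^*$ is determined by $\mathcal F_m$ and $X$. Hence
$$\nu(i)=(\Gamma_{a+1}^R\cdots\Gamma_j^R)(\pi_a^*,i)$$
is a subprobability vector determined by $(\mathcal F_m,X,R)$. Given these data, $\pi_j$ has law $f_{j,m}(\cdot,R\mid X)$. So
$$\Pr\bigl(f_{j,m}(\pi_j,R\mid X)<\nu(\pi_j)/L\bigr)\le1/L.$$
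If $|I_a|=m$, then $\pi_a^*=\pi_a$. The actual trajectory is then one term of the matrix product, so $\nu(\pi_j)\ge2^{-(s_{a+1}+\dots+s_j)}$. This proves (iv).

Now assume (i)–(iv), and suppose that the inequality in part 2 fails for some $a<j$. Put $m=|I_a|\ge|I_j|$, and let $w$ be the power of two in $[|J_{j-1}|,\,2|J_{j-1}|)$. By (iv),
$$f_{j,m}(\pi_j,R\mid X)\ge L^6\max\Bigl(\frac1{|J_j|},\ \frac{|J_{j-1}|}{|J_a|}\Bigr).$$
By (i) and (iii),
$$2f_{j,m}(\pi_j,R)\le\frac{2L^2}{|J_j|},\qquad\frac{L^4w}m\le\frac{2L^5|J_{j-1}|}{|J_a|}.$$
By (ii), $R$ is $m$-central. Thus $X\in S_m(j,\pi_j,R,w)$, so $W_j\ge w$ and pass $j$ is smooth. ∎

### 4.5 Completing the proof

Put $\tau=\log T+9\log L$, and work on the typical event of Lemmas 7 and 8. We claim that if $a<k$ and $\varepsilon_k\ge\varepsilon_a/2$, then
$$\sum_{j=a+1}^k(s_j+\xi_j)\ge\varepsilon_a-\varepsilon_k-\tau. \tag{8}$$

If all these passes are smooth, (8) follows from Lemma 7. Otherwise let $j$ be the last non-smooth one. Since $\varepsilon_j\ge\varepsilon_a/2\ge\varepsilon_a-\varepsilon_{j-1}$, Lemma 8 gives
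$$s_{a+1}+\dots+s_j\ge\varepsilon_a-\varepsilon_j-\Delta_j-7\log L\ge\varepsilon_a-\varepsilon_j-\tau.$$
By Lemma 7, the remaining passes contribute at least $\varepsilon_j-\varepsilon_k$. This proves (8).

Now divide the passes into phases. Set $a_0=0$. As long as $\varepsilon_{a_t}>4\tau$, let $a_{t+1}$ be the last index $k$ with $\varepsilon_k\ge\varepsilon_{a_t}/2$. Since $\varepsilon_p=0$ and every $\Delta_j\le\tau$, we have $a_t<a_{t+1}<p$ and
$$\varepsilon_{a_{t+1}}-2\tau<\tfrac12(\varepsilon_{a_t}-2\tau).$$
Also $\varepsilon_0=\sum_j\Delta_j\le p\tau$. A phase can therefore start at $a_t$ only if $2\tau<2^{-t}p\tau$, so there are at most $\log p$ phases.

Summing (8) over the phases, we find that typically
$$\sum_{j=1}^p(s_j+\xi_j)\ge\log n-(\log p+4)\tau.$$
The left side is always nonnegative, and the exceptional probability is $O(1/\log n)$. Hence
$$\sum_j\mathbb Es_j\ge\log n-(\log p+4)\tau-O(p).$$
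With Lemma 5 and $p\le\log n$, this gives
$$2\log n\le(p+\log p+4)\log T+O(p)+O\bigl((\log\log n)^2\bigr).$$

Lemma 5 also gives $\log T+9p\ge(\log n)/p+p\ge2\sqrt{\log n}$. For large $n$ the last error term is therefore at most $\log T+9p$, and
$$2\log n\le(p+\log p+5)\log T+O(p).$$
So $T\ge c\,n^{2/(p+\log p+5)}$, which proves Theorem 1. ∎

## 5. Proof of Theorem 2

The framework of this section comes from Yu [11] and Pang [9]: take Fourier transforms of threshold sequences, split them by distance from the threshold, and apply the large sieve to a random gap. We choose the gap among integers with no small prime factor. A single pass of cost $O(nz)$ then reduces the squared displacement by a factor of nearly $z$.

For an array $\sigma$ of ranks put $F(\sigma)=\sum_i|\sigma_i-i|$ and $Q(\sigma)=\sum_i(\sigma_i-i)^2$. As in [1], the number of comparisons in an $h$-pass is at most
$$n+2F(\sigma)/h\le n+2\sqrt{nQ(\sigma)}/h. \tag{9}$$
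Indeed, an inverted pair $i<i'$ has $\sigma_i-i\ge(i'-i)/2$ or $i'-\sigma_{i'}\ge(i'-i)/2$. Charge it to $i$ or $i'$ accordingly. A position $i$ receives at most $2|\sigma_i-i|/h$ charges from its own chain.

For $0\le r\le n$ define
$$u_r(i)=\mathbf 1_{\sigma_i\le r}-\mathbf 1_{i\le r},\qquad\mu_r=\sum_i\bigl|i-r-\tfrac12\bigr|\,|u_r(i)|,\qquad\hat u_r(\theta)=\sum_k u_r(k)e^{2\pi\mathrm ik\theta}.$$
Summing the contribution of each position over $r$ gives
$$\sum_r\|u_r\|_1=F(\sigma),\qquad\sum_r\mu_r=Q(\sigma)/2. \tag{10}$$

**Lemma 9.** Let $\sigma$ be a random array with $\mathbb EQ(\sigma)\le nD^2$, and let $2\le z\le\sqrt D$. There is an integer $h\in(D/z,\,2D/z]$ such that the array $\sigma'$ obtained by an $h$-pass satisfies
$$\mathbb EQ(\sigma')\le C_1nD^2(\log z)^2/z,$$
where $C_1\ge1$ is absolute.

*Proof.* First fix $\sigma$ and $h$. Let $e_{r,a}$ be the sum of $u_r$ over chain $a$; the pass preserves it. After the pass, the support of $u_r$ on that chain consists of the $|e_{r,a}|$ positions nearest to $r+\frac12$ on one side. They contribute at most $h(1+\dots+|e_{r,a}|)\le he_{r,a}^2$ to $\mu_r$. By (10), Parseval's identity and $\hat u_r(0)=0$,
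$$Q(\sigma')\le2\sum_r\sum_{0<k<h}|\hat u_r(k/h)|^2. \tag{11}$$
From here on, $u_r$ and $\mu_r$ refer to $\sigma$.

For $y\ge2$ define a seminorm by
$$\|u\|_{[y]}^2=\sum_{y<q\le2y}\ \sum_{\substack{0<k<q\\ \gcd(k,q)=1}}|\hat u(k/q)|^2.$$
The large sieve inequality [8] gives $\|u\|_{[y]}^2\le(N+4y^2)\|u\|_2^2$ whenever $u$ is supported in an interval of $N$ integers. We claim that
$$\|u_r\|_{[y]}^2=O\bigl(y^2\sqrt{\mu_r}+\mu_r\log y\bigr). \tag{12}$$

We may assume $u_r\ne0$, so that $v:=\sqrt{\mu_r}\ge1$. Split $u_r$ according to the distance $d=|i-r-\frac12|$.

- The part with $d\le v$ lies in an interval of $O(v)$ integers. Its seminorm is $O(y\sqrt v+v)$.
- For $1\le l\le\lceil\log y\rceil$, the part with $2^{l-1}v<d\le2^lv$ has at most $2^{1-l}v$ nonzero entries. If it contributes $\mu_{r,l}$ to $\mu_r$, its seminorm is $O(y\sqrt{2^{-l}v}+\sqrt{\mu_{r,l}})$.
- The remaining part has at most $v/y$ nonzero entries. Bounding its transform trivially at each of the at most $4y^2$ frequencies gives seminorm $O(v)$.

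The triangle inequality and Cauchy–Schwarz now give (12).

Put $\eta=D/z\ge z$. Choose $h$ uniformly among the integers in $(\eta,2\eta]$ with no prime factor at most $z$. There are at least $c\eta/\log z$ such integers. For $\eta\ge z^{C}$ this follows from the fundamental lemma of sieve theory [2] and Mertens' estimate. For $z\le\eta<z^C$ it suffices to count the primes in $(\eta,2\eta]$.

Hence $\Pr(q\text{ divides }h)=O((\log z)/q)$ for every $q$. Moreover, each fraction $k/h$ in (11) has reduced denominator in $(z,2\eta]$. Summing over $y=z,2z,4z,\dots$ below $2\eta$ and using (12),
$$\mathbb E_hQ(\sigma')\le C\log z\sum_r\sum_y\frac{\|u_r\|_{[y]}^2}{y}=O\Bigl(\log z\sum_r\Bigl(\eta\sqrt{\mu_r}+\frac{\mu_r\log z}z\Bigr)\Bigr).$$
By (10), $\sum_r\sqrt{\mu_r}\le\sqrt{nQ(\sigma)}$. Averaging over $\sigma$ gives the bound $O(nD^2(\log z)^2/z)$, and some fixed $h$ does at least as well as the average. ∎

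*Proof of Theorem 2.* Put
$$\kappa=n^{2/(p+1/2)}\ge2,\qquad t=C_2\kappa(\log\kappa)^4,\qquad\lambda=C_1(\log t)^2.$$
Choose the absolute constant $C_2$ so large that $t\ge256\lambda^2\kappa$.

Start with $D_0=n$. While $D_{j-1}>t$, apply Lemma 9 to the current random array with $D=D_{j-1}$ and $z=z_j:=\min(t,\sqrt{D_{j-1}})$. Use the resulting gap as $h_j$, and set
$$D_j=D_{j-1}\sqrt{\lambda/z_j}.$$
Then $\mathbb EQ\le nD_j^2$ after pass $j$. Once $D_j\le t$, finish with gap 1. By (9), every pass costs at most $3nt$ comparisons on average.

Since $z_j\ge\sqrt t\ge16\lambda$, we have $D_j\le D_{j-1}/4$. The quantity $D_{j-1}/z_j=\max(D_{j-1}/t,\sqrt{D_{j-1}})$ therefore at least halves at each step. So the gaps are strictly decreasing and less than $n$.

It remains to count the passes. The numbers $y_j=D_j/\lambda^2$ satisfy
$$y_j\le\max\bigl(y_{j-1}/\sqrt\kappa,\ y_{j-1}^{3/4}\bigr).$$
Thus $y_{j-1}\le\kappa^a$ implies $y_j\le\kappa^{\psi(a)}$, where $\psi(a)=\max(a-\frac12,\frac34a)$. Initially we may take $a=\frac p2+\frac14$, and the process has stopped once $a\le1$.

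For $p\ge3$, after $p-3$ steps we reach $a=\frac74$, and two more steps give $\frac{21}{16}$ and then $\frac{63}{64}$. For $p=2$, one step gives $\frac{15}{16}$. For $p=1$, no step is needed.

Including the final pass, there are at most $p$ passes. Their total cost is at most $3pnt$, and $\log\kappa\le2(\log n)/p$. ∎

## 6. The upper bound for three passes

Take the gaps $(h,g,1)$ with $g=\lceil n^{1/4}\rceil$ and $h=g^2+1$, as proposed in [5]. By [5, Theorem 2], for coprime $h$ and $g$ the first two passes make on average $n^2/(4h)+O(n)$ and $O(\sqrt h\,n^{3/2}/g+hn)$ moves, respectively. Both are $O(n^{3/2})$. We show that the third pass costs $O(ng\sqrt h)=O(n^{3/2})$.

Generate the input from independent uniform values in $[0,1]$. Fix $\theta\in[0,1]$, and call a key *small* if its value is at most $\theta$. For $1\le b\le h$, let $Y_b$ count the small keys in the $h$-chain starting at position $b$. These are independent binomial variables. Let $N=\sum_bY_b$.

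Let $Z_a$ count the small keys in the $g$-chain starting at $a$ after the first pass. At that time the small keys fill the first $Y_b$ places of $h$-chain $b$. As $\gcd(g,h)=1$, the number of these places in $g$-chain $a$ differs from $Y_b/g$ by at most 1. Thus $Z_a-N/g$ is a sum of $h$ independent terms bounded by 1 in absolute value, and its variance is at most $h$.

To control its mean, let $\rho(i)$ be the probability that position $i$ holds a small key after the first pass. Then
$$\rho(b+(l-1)h)=\Pr(Y_b\ge l).$$
The chain lengths are nonincreasing in $b$ and differ by at most one. Hence
$$\Pr(Y_1\ge l)\ge\dots\ge\Pr(Y_h\ge l)\ge\Pr(Y_1\ge l+1),$$
so $\rho$ is nonincreasing. Its sums over the residue classes modulo $g$ therefore differ from one another by at most 1. It follows that $|\mathbb E(Z_a-N/g)|\le1$, and so
$$\mathbb E|Z_a-N/g|\le\sqrt h+1.$$

Let $\sigma$ be the array of ranks after the second pass. Its small keys fill the first $Z_a$ places of $g$-chain $a$. The number of positions $i\le N$ in that chain is within 1 of $N/g$. In the notation of Section 5,
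$$\mathbb E\|u_N\|_1\le g(\sqrt h+2).$$

Finally, choose $\theta$ uniformly in $[0,1]$. Then $N$ is uniform on $\{0,\dots,n\}$ and independent of the input ranks. By (10),
$$\mathbb EF(\sigma)\le(n+1)\,g(\sqrt h+2).$$
By (9), the third pass costs $O(ng\sqrt h)$ on average. Together with Section 3, this proves $A_3(n)=\Theta(n^{3/2})$ and completes the proof of Theorem 3. ∎
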